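\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\Tv}{T^{\mathsf v}}
\newcommand{\tl}{\tilde\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\interior}{int}

\title[Exotic smooth structures in fixed dimension]{Exotic smooth structures on bundles\\ with fibers of fixed dimension}
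\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goette and Igusa constructed virtually all stable exotic smooth structures on a smooth bundle over a $q$-manifold, provided that the fiber dimension $N$ is odd and at least $2q+3$. We prove their theorem for every odd $N\ge5$ and every $q$. It is false for $N=1,3$. Hatcher's construction is replaced by a surgery, modeled on the trefoil knot, along a family of embedded circles. It follows that for all odd $N\ge5$ and all $k>0$ there are elements of $\pi_{4k}B\Diff_\partial(D^N)$ with nonzero higher torsion, and that stabilization of concordances of $D^n$ is rationally surjective in all degrees exactly when $n\ge4$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and outline}

The higher torsion invariants of Igusa--Klein \cite{I1}, Bismut--Lott \cite{BL} and Dwyer--Weiss--Williams \cite{DWW} can tell apart smooth bundles which are fiberwise homeomorphic. We use the Igusa--Klein torsion, denoted by $\tau$, with components $\tau_{2k}$ of degree $4k$. Its properties are recalled in Section \ref{ss:torsion}.

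Goette and Igusa \cite{GI} asked which values this invariant takes on the smooth structures of a given topological bundle. They answered the question by inserting versions of Hatcher's disk bundle into the fibers. Hatcher's construction starts from a vector bundle whose rank exceeds the dimension of the base, so the answer applies only when the fibers are much larger than the base. The purpose of this paper is to remove every relation between the two dimensions.

\subsection{Statement of results}

Let $p:M\to B$ be a smooth bundle whose base and fiber are compact oriented manifolds of dimensions $q$ and $N$, with oriented vertical tangent bundle $\Tv M$. The fiber may have boundary. In this introduction $B$ is closed. Coefficients are real unless indicated, and $\PD$ is Poincar\'e duality.

An \emph{exotic smooth structure} on $M$ is a smooth bundle with a fiberwise tangential homeomorphism to $M$. One stabilizes by passing to linear disk bundles over $M$. We write $\cS(M)$ for the set of equivalence classes of stable exotic smooth structures. This is $\pi_0\widetilde\cS^s_B(M)$ in the notation of Goette, Igusa and Williams, who computed it as follows.

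\begin{thm}[\cite{GIW}, after \cite{DWW}]
$\cS(M)$ is a finitely generated abelian group. The smooth structure class is a homomorphism
\[
\Theta:\cS(M)\to H_{q-4\bullet}(M):=\bigoplus_{k>0}H_{q-4k}(M;\RR)
\]
which induces an isomorphism $\cS(M)\otimes\RR\cong H_{q-4\bullet}(M)$.
\end{thm}

An \emph{$h$-cobordism bundle on $M$} is a smooth bundle $W\to B$ of $h$-cobordisms from $M$ to another bundle $M'$, its \emph{top}. It is identified with $M\times I$ near the bottom $M\times0$ and the sides $\partial^{\mathsf v}M\times I$. We call $W$ \emph{topologically trivial} if this identification has been extended to a fiberwise homeomorphism $M\times I\to W$. This homeomorphism is smooth near a deformation retract, so it is tangential in a preferred way. Thus $W$ defines an element $[W]\in\cS(M\times I)=\cS(M)$ and a class $\Theta(W)$.

The constructions of \cite{GI} produce such $h$-cobordism bundles when $N\ge2q+3$. Our main theorem replaces $2q+3$ by $5$.

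\begin{thm}[Theorem \ref{main}, Proposition \ref{sharp}]\label{intro:main}
Let $N\ge5$ be odd and let $q$ be arbitrary. Then $\cS(M)$ has a subgroup of finite index, all of whose elements are represented by topologically trivial $h$-cobordism bundles on $M$ itself. In particular the classes $\Theta(W)$ span $H_{q-4\bullet}(M)$. Both assertions fail in general for $N=1$ and $N=3$.
\end{thm}

If $N\ge4$ is even, the theorem applies to $M\times I$.

The top $M'$ is a smooth bundle fiberwise homeomorphic to $M$, so it has a relative torsion $\tau(M',M)$. We determine its possible values up to multiples. Here $\zeta$ is the Riemann zeta function.

\begin{thm}[Theorem \ref{values}]
Let $N\ge5$ be odd and let $\beta_k\in H^{4k}(B;\QQ)$ for $k>0$. The following are equivalent.
\begin{enumerate}
\item Each $\PD\beta_k$ lies in $p_*H_{q-4k}(M;\QQ)$.
\item There are an integer $n>0$ and a topologically trivial $h$-cobordism bundle on $M$ whose top satisfies $\tau(M',M)=n\sum_k\zeta(2k+1)\beta_k$.
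\end{enumerate}
\end{thm}

The case of a trivial disk bundle over a sphere concerns diffeomorphism groups. Let $C(D^n)$ be the concordance group of the disk and let $\cH(*)=\operatorname{hocolim}_nBC(D^n)$ be the stable $h$-cobordism space of a point.

\begin{thm}[Corollary \ref{disks}]\label{intro:disks}
For all odd $N\ge5$ and all $k>0$, the homomorphism $\tau_{2k}:\pi_{4k}B\Diff_\partial(D^N)\to\RR$ is nonzero. The map $BC(D^n)\to\cH(*)$ is surjective on all rational homotopy groups if and only if $n\ge4$.
\end{thm}

\subsection{Outline of the proofs}

A circle bundle with Euler class $x$ has torsion proportional to $x^{2k}$ in degree $4k$. So there is torsion in every degree already in fiber dimension one. The problem is to move it into a topologically trivial bundle.

\subsubsection{Trefoil handles}
We first show that families of circles embedded in a spin $5$-plane bundle can have arbitrarily high nonzero powers of $x$ (Theorem \ref{embedding}). We take a generic family of closed curves over a large projective space, and find a submanifold, dual to a power of $x$, which misses all singular curves. Along such a family we attach a \emph{trefoil handle}. This is the mapping torus of a map of order $6$ which acts on homology like the monodromy of the trefoil. The result is an $h$-cobordism bundle on a disk bundle. Its torsion is $(2^{2k}-1)(3^{2k}-1)$ times that of a circle bundle (Theorem \ref{trefoil torsion}).

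\subsubsection{Spheres and horizontal cycles}
These examples live over bases which we do not control. Since $h$-cobordisms on a disk can be added, we can exchange the base for $Z\times S^{4k}$, with a prescribed vertical tangent bundle over a prescribed manifold $Z$ (Theorem \ref{spherical}). Next we represent the homology of $M$ by submanifolds $Z$ with thickenings $Z\times D^{4k}$ that are immersed by $p$ (Lemma \ref{cycles}). The examples are inserted along these. In small fiber dimension different cycles cannot be made disjoint, so we treat them one after another and stack the resulting $h$-cobordisms.

\subsection{Comparison to earlier work}

Jain \cite{Ja} proved the rigidity conjecture of \cite{GI} for even dimensional fibers. He also records an observation of Randal-Williams: an unstable tangential homeomorphism between bundles with closed fibers forces them to be diffeomorphic. The results of \cite{GI} should therefore be read in terms of topologically trivial $h$-cobordism bundles, and we follow Jain in this. By his duality theorem the class of the top is $2\Theta(W)$ when $N$ is odd, so passing between $W$ and its top only changes a factor $2$. Our proofs use \cite{GIW} and Hatcher's disk bundles, but not the main theorems of \cite{GI}.

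The classes in Theorem \ref{intro:disks} were found by Farrell and Hsiang \cite{FH} in the concordance stable range. Krannich \cite{Kr} reached degrees up to about $N$. The best previous result known to us is due to Krannich and Randal-Williams \cite{KRW}. They compute $\pi_*B\Diff_\partial(D^{2n+1})\otimes\QQ$, including its $K$-theory summand, in degrees below $3n-7$, and the rational homotopy type of $BSTop(2n+1)$ in the corresponding range. This bears on Theorem \ref{intro:main} for $q$ up to about $3N/2$. See also Ebert \cite{Eb}. Results in all degrees are known for a different family of invariants, the topological Pontryagin classes \cite{GRW,KK}. We know of no earlier result of this kind for the higher torsion of disk bundles. Unlike \cite{KRW}, we only construct classes and give no upper bound on the unstable groups.

Several of our ideas have earlier sources. Insertion along an immersion, and the computation of $\Theta$ by reduction to disk bundles, come from \cite{GI,GIW}. The weights $2,3$ and $1,6$ are those of Petrie's equivariant degree one map between representation spheres of the circle; see \cite{MP}. The convex hulls in Section \ref{ss:circles} are a form of Vassiliev's resolution of the discriminant \cite{Va}. Theorem \ref{embedding} was suggested by Goodwillie's calculation of the localized equivariant homology of free loop spaces \cite{Go}. Horizontal cycles are obtained from Gromov's theorem on directed embeddings \cite{Gr,EM}.

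\section{The trefoil example}

In this section and the next, $Z$ is a closed connected oriented manifold of dimension $z$ with orientation class $\omega\in H^z(Z)$. For a Hermitian line bundle $\xi$ we write $\xi^a$ for its tensor powers and $x=c_1(\xi)$. Disk and sphere bundles are denoted by $D(-)$ and $S(-)$, and $\epsilon^n$ is the trivial real $n$-plane bundle. Corners are rounded when necessary.

\subsection{Embedded circle bundles}\label{ss:circles}

\begin{thm}[Embedding Theorem]\label{embedding}
Let $\eta$ be a spin $5$-plane bundle over $Z$ and let $j>0$. There are a closed oriented $(z+2j)$-manifold $P$, a smooth map $f:P\to Z$ and a Hermitian line bundle $\xi$ over $P$ such that
\begin{enumerate}
\item $\langle x^jf^*\omega,[P]\rangle\ne0$;
\item there is a smooth embedding $S(\xi^6)\times_PD(\xi^2\oplus\xi^3)\to f^*\eta$ over $P$.
\end{enumerate}
\end{thm}

We use spinors to prescribe the normal bundle of the circles by a condition which fails only in codimension $4$.

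\begin{lem}\label{spin}
Let $\eta$ and $\nu$ be spin vector bundles of ranks $5$ and $4$ over a manifold. There are a vector bundle $\cE$ and a closed set $\Delta\subset\eta\oplus\cE$ with the following properties. The set $\Delta$ contains $0\oplus\cE$ and is the union of three smooth fiber subbundles of codimension at least $4$. Each $(u,\alpha)\notin\Delta$ determines an isomorphism from the fiber of $\nu$ to $u^\perp\subset\eta$, which depends smoothly on $(u,\alpha)$.
\end{lem}

\begin{proof}
Since $Spin(5)=Sp(2)$, we may view $\eta$ as the bundle of trace free self-adjoint endomorphisms of a quaternionic plane bundle $\mathbb S$. A vector $u\ne0$ has a positive and a negative eigenline $\mathbb S_u^\pm$. Its orthogonal complement consists of the off-diagonal endomorphisms, so $u^\perp=\Hom_\HH(\mathbb S_u^+,\mathbb S_u^-)$. Since $Spin(4)=Sp(1)\times Sp(1)$, we also have $\nu=\Hom_\HH(\Lambda^+,\Lambda^-)$ for quaternionic line bundles $\Lambda^\pm$.

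Put $\cE=\Hom_\HH(\Lambda^+\oplus\Lambda^-,\mathbb S)$. For $u\neq0$ let $\alpha^\pm:\Lambda^\pm\to\mathbb S_u^\pm$ be the two diagonal components of $\alpha$. Define $\Delta$ to be the union of $\{u=0\}$, $\{u\ne0,\ \alpha^+=0\}$ and $\{u\ne0,\ \alpha^-=0\}$. It is closed, and the three codimensions are $5,4,4$. Outside $\Delta$ the isomorphism is $\beta\mapsto\alpha^-\beta(\alpha^+)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
Put
\[
r=2(z+2j),\qquad R=Z\times\CC P^{j+r},\qquad d=\dim R=z+2j+2r.
\]
Let $\xi$ be the square of the Hopf bundle, pulled back to $R$. Then $\nu=\xi^2\oplus\xi^3$ is spin, because $c_1(\nu)=5x$ is even. Take $\cE$ and $\Delta$ from Lemma \ref{spin} and let $S=S(\xi^6)\to R$.

Consider a smooth section $(c,\alpha)$ of the pullback of $\eta\oplus\cE$ to $S$. For each $b\in R$ this gives a closed curve $c:S_b\to\eta_b$, with velocity $c'$. Call $s\in S_b$ \emph{bad} if $(c'(s),\alpha(s))\in\Delta$, or if $c(s)=c(t)$ for some $t\ne s$ in $S_b$. The set $\Sigma\subset S$ of bad points is compact. Indeed, if $c(s_i)=c(t_i)$ with $s_i\ne t_i$ in the same fiber, and both sequences converge to $s$, then $c'(s)=0$.

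\smallskip
\emph{Claim 1. For generic $(c,\alpha)$ and all $m\ge1$, the set of $m$-tuples of distinct bad points in a common fiber is covered by the smooth images of countably many manifolds of dimension at most $d-3m/2$.}

Group the points of such a tuple into blocks according to the value of $c$. If a block is a single point which does not satisfy the $\Delta$-condition, add a second point of the fiber with the same value of $c$. We get at least $m$ distinct points, divided into blocks of two kinds.

A block of the first kind is one point satisfying the $\Delta$-condition. It contributes one parameter and at least $4$ equations. A block of the second kind consists of $l\ge2$ points with the same value of $c$. It contributes $l$ parameters and $5(l-1)$ equations. All these equations are independent conditions on the $1$-jets of $(c,\alpha)$ at distinct points of $S$. By multijet transversality \cite[II.4.13]{GG}, for generic $(c,\alpha)$ each of the countably many resulting systems defines a manifold of the expected dimension. Starting from $d$, a block of the first kind lowers this dimension by at least $3$. A block of the second kind lowers it by $4l-5\ge3l/2$. This proves Claim 1.

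\smallskip
Fix such a section. Let $V=\bigoplus_{i=1}^r\xi^{6i}$, a bundle of real rank $2r$, and define
\[
\gamma:S\to V,\qquad\gamma(s)=(s,s^{\otimes2},\dots,s^{\otimes r}).
\]
Let $K_b\subset V_b$ be the convex hull of $\gamma(\Sigma\cap S_b)$. It is compact, and possibly empty.

\smallskip
\emph{Claim 2. There is a smooth section $\sigma$ of $V$ with $\sigma(b)\notin K_b$ for all $b$.}

The convex combinations of at most $r$ points of $\gamma(\Sigma)$ in a common fiber form a compact subset of $V$. By Vandermonde's determinant, $\gamma$ takes any $r$ distinct points of $S_b$ to linearly independent vectors. So this compact set misses the zero section, and hence every sufficiently small section. By Claim 1, the convex combinations of $m>r$ distinct points are covered by the smooth images of countably many manifolds of dimension at most
\[
d-\tfrac32m+(m-1)<d-\tfrac12r=2r.
\]
A generic section misses them by transversality. This proves Claim 2.

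\smallskip
Separating $\sigma(b)$ from $K_b$ by a real hyperplane, we find $v\in V_b$ with
\begin{equation}\label{separate}
\langle v,\gamma(s)-\sigma(b)\rangle>0\quad\text{for all }s\in\Sigma\cap S_b.
\end{equation}
The vectors satisfying \eqref{separate} form a fiberwise convex subset of $V$, which is open because $\Sigma$ is compact. A partition of unity gives a smooth section $\phi$ with values in this subset, and we may take $\phi$ transverse to the zero section. Let $P=\phi^{-1}(0)$ and let $f$ be the projection to $Z$.

The manifold $P$ is dual to the Euler class $e(V)=6^rr!\,x^r$. Hence
\[
\langle x^jf^*\omega,[P]\rangle=6^rr!\,\langle x^{j+r}\omega,[R]\rangle\ne0.
\]
The zero vector satisfies \eqref{separate} only if $S_b$ has no bad points. So over $P$ the map $c$ is a fiberwise embedding, and $\alpha$ identifies its vertical normal bundle with $\nu$. A fiberwise tubular neighborhood gives (2).
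\end{proof}

\subsection{Trefoil handles}\label{ss:handles}

Let $\mu_a$ be the group of $a$-th roots of unity. Let $t\in\mu_6$ act on $S^4\subset\CC^2\oplus\RR$ by
\[
t(w_1,w_2,h)=(t^2w_1,t^3w_2,h).
\]
In the equator $S^3$ consider the join $J$ of $\mu_3\times0$ and $0\times\mu_2$. It is an invariant graph. It has three vertices with stabilizer $\mu_2$, two vertices with stabilizer $\mu_3$, and one free orbit of six edges. It is a spine of the Milnor fiber of $w_1^3+w_2^2$, and a generator of $\mu_6$ acts as the monodromy of the trefoil.

Remove from $S^4$, equivariantly, five open balls around the vertices of $J$ and then six open tubes around what remains of the edges. Call the resulting compact $\mu_6$-manifold $Q$. The north pole is a fixed point in its interior, with tangential weights $2$ and $3$.

\begin{lem}\label{Q}
$Q$ is simply connected and $\partial Q$ is connected. If $t$ generates $\mu_6$, then $t-1$ is an automorphism of $\widetilde H_*(Q;\ZZ)$.
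\end{lem}

\begin{proof}
The first sentence holds because $J$ is connected and has codimension $3$. By Alexander duality, $\widetilde H_*(Q;\ZZ)$ is $H^1(J;\ZZ)$ placed in degree $2$. This is equivariant since $\mu_6$ preserves orientation. On
\[
H_1(J;\ZZ)=\widetilde H_0(\mu_3;\ZZ)\otimes\widetilde H_0(\mu_2;\ZZ),
\]
and hence on its dual, $t$ has characteristic polynomial $X^2-X+1$. Its value at $X=1$ is $1$.
\end{proof}

Let $\xi$ be a Hermitian line bundle over a compact manifold $P$. For a $\mu_6$-manifold $A$ put
\[
A_\xi=S(\xi)\times_{\mu_6}A.
\]
This is a bundle over $P$ with structure group $S^1$. Its fiber is the mapping torus of a generator of $\mu_6$ on $A$. For example, $(\mu_6/\mu_a)_\xi=S(\xi^a)$.

\begin{defn}
Let $N\ge5$ and let $\eta'$ be an oriented $(N-5)$-plane bundle over $P$. The \textbf{trefoil handle} is the bundle
\[
T=Q_\xi\times_PD(\eta')\times I
\]
with fibers of dimension $N+1$. The north pole and the zero section give a copy of $S(\xi^6)$ in the face $Q_\xi\times_PD(\eta')\times0$. The \textbf{base} of the handle is a small tubular neighborhood
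\[
U\cong S(\xi^6)\times_PD(\xi^2\oplus\xi^3\oplus\eta')
\]
of this copy in that face.
\end{defn}

Suppose that $\eta$ is an oriented $N$-plane bundle over $P$ and that $U$ has been embedded over $P$ in the interior of $D(\eta)$. Attach the handle to $D(\eta)\times1$ to obtain
\[
W(\xi)=D(\eta)\times I\cup_UT.
\]

\begin{prop}\label{hcob}
$W(\xi)$ is an $h$-cobordism bundle on $D(\eta)$.
\end{prop}

\begin{proof}
We work in one fiber and keep the letters $W,T,U$. Put $A=Q\times D^{N-5}\times I$. It is simply connected. So is $\partial A$, which is the double of a simply connected manifold along its connected boundary. The pair $(T,U)$ is the mapping torus of $(A,A_0)$, where $A_0\subset\partial A$ is an invariant $(N-1)$-disk.

By Lemma \ref{Q} and the Wang sequence, $H_*(T,U;\ZZ)=0$. The map $\pi_1U\to\pi_1T$ is an isomorphism of infinite cyclic groups. By excision and van Kampen's theorem, $W$ is acyclic and simply connected, hence contractible.

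The top of $W$ is the union of $D^N-\interior U$ and $\partial T-\interior U$ along $\partial U$. The first piece is simply connected, since the core of $U$ has codimension at least $4$. The second piece and $\partial U$ are the mapping tori of the simply connected manifolds $\partial A-\interior A_0$ and $\partial A_0$. So the inclusion of $\partial U$ in the second piece is an isomorphism on $\pi_1$, and the top is simply connected. By Poincar\'e duality its inclusion in $W$ is a homology equivalence, hence a homotopy equivalence.
\end{proof}

\subsection{Higher Reidemeister torsion}\label{ss:torsion}

The torsion $\tau(E)\in\bigoplus_{k>0}H^{4k}(B)$ is a characteristic class of smooth bundles $E\to B$ with compact oriented fibers on whose rational homology $\pi_1B$ acts unipotently. It has the following properties \cite{I2,I3}; see also \cite[\S1.3]{GI}.
\begin{enumerate}
\item[(T1)] If $E_1,E_2$ are glued along a codimension $0$ subbundle of their vertical boundaries, and all terms are defined, then
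\[
\tau(E_1\cup E_2)=\tau(E_1)+\tau(E_2)-\tau(E_1\cap E_2).
\]
\item[(T2)] An oriented linear disk bundle over $E$ has the same torsion as $E$. An oriented linear disk bundle over $B$ has torsion zero.
\item[(T3)] $\tau_{2k}(S(\xi))=(-1)^{k+1}\zeta(2k+1)\,x^{2k}/(2k)!$ for a Hermitian line bundle $\xi$.
\item[(T4)] An oriented linear $S^n$-bundle over $S(\xi)$, viewed as a bundle over $B$, has torsion $\chi(S^n)\,\tau(S(\xi))$.
\end{enumerate}
Property (T4) is the transfer axiom, since the transfer of an oriented circle bundle vanishes in cohomology.

An $h$-cobordism bundle $W$ on $M$ always has a relative torsion $\tau(W,M)$. It equals $\tau(W)-\tau(M)$ in the unipotent case, and it is a relative class if $W$ is trivialized over part of the base. It is unchanged by stabilization with a linear disk bundle and by extension by a product. If $M'$ is the top and $N$ is the fiber dimension of $M$, duality gives $\tau(W,M')=(-1)^N\tau(W,M)$ \cite{I1,I2}. So the relative torsion of the two ends is
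\begin{equation}\label{top}
\tau(M',M):=\tau(W,M)-\tau(W,M')=2\tau(W,M)\qquad(N\text{ odd}).
\end{equation}
In the unipotent case this is $\tau(M')-\tau(M)$.

\begin{thm}\label{trefoil torsion}
For every $k>0$,
\[
\tau_{2k}(W(\xi))=(-1)^{k+1}\zeta(2k+1)\,(2^{2k}-1)(3^{2k}-1)\,\frac{x^{2k}}{(2k)!}.
\]
\end{thm}

\begin{proof}
Each bundle below has contractible fibers or a connected structure group, so its torsion is defined. Put $u_a=\tau_{2k}(S(\xi^a))$. By (T3), $u_a=a^{2k}u_1$.

The bundle $(S^4)_\xi$ is a linear $S^4$-bundle over $S(\xi^6)$, so its torsion is $2u_6$. We recover it from $Q_\xi$ in two steps. First we glue in the tubes $S(\xi)\times D^1\times D^3$ along $S(\xi)\times D^1\times S^2$. By (T1), (T2) and (T4), this adds $u_1-2u_1$ to the torsion. Then we glue in linear $D^4$-bundles over $S(\xi^2)$ and $S(\xi^3)$ along their boundaries. This adds $u_2+u_3$, since $\chi(S^3)=0$. Therefore
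\[
\tau_{2k}(Q_\xi)=2u_6+u_1-u_2-u_3.
\]
By (T2), $T$ has the same torsion as $Q_\xi$, the base $U$ has torsion $u_6$, and $D(\eta)\times I$ has torsion zero. One more application of (T1) gives
\[
\tau_{2k}(W(\xi))=u_6+u_1-u_2-u_3=(2^{2k}-1)(3^{2k}-1)u_1.\qedhere
\]
\end{proof}

\section{Variations of the trefoil construction}

Throughout this section $N\ge5$ is odd and $k>0$. We adapt the example first to a given vector bundle, then to a given base, and finally to a given manifold bundle.

\subsection{Twisted version}

\begin{prop}\label{twisted}
Let $\eta$ be any oriented $N$-plane bundle over $Z$. There are a closed oriented $(z+4k)$-manifold $P$, a smooth map $f:P\to Z$ and an $h$-cobordism bundle $W$ on $D(f^*\eta)$ with $\langle\tau_{2k}(W)f^*\omega,[P]\rangle\ne0$.
\end{prop}

\begin{proof}
Let $Z_1\to Z$ be the bundle of oriented $5$-planes in $\eta$, with $Z_1=Z$ if $N=5$. Its fiber is $SO(N)/(SO(5)\times SO(N-5))$. Since $N$ is odd, the subgroup has maximal rank, so the fiber has nonzero Euler characteristic. By the transfer, $Z_1\to Z$ is surjective on rational homology. Let $Z_2\to Z_1$ be the $K(\ZZ/2,1)$-fibration which kills $w_2$ of the tautological $5$-plane bundle. It is a rational homology equivalence.

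By Thom's theorem on representing homology classes, there is a closed connected oriented $z$-manifold $Z'$ with a map to $Z_2$ such that $Z'\to Z$ has nonzero degree. Over $Z'$ we have $\eta=\eta_5\oplus\eta'$, where $\eta_5$ is spin of rank $5$. Apply Theorem \ref{embedding} to $Z'$ and $\eta_5$ with $j=2k$. Take the product of the resulting embedding with the identity of $\eta'$ and rescale. This embeds the base $U$ of the trefoil handle in the interior of $D(f^*\eta)$, where $f$ is the composite $P\to Z'\to Z$. By Proposition \ref{hcob} and Theorem \ref{trefoil torsion}, $W=W(\xi)$ has the required property.
\end{proof}

\subsection{Spherical version}

Let $\eta$ be an oriented $N$-plane bundle over $Z$. Put
\[
L=Z\times D^{4k},\qquad E=D(\eta)\times D^{4k}\to L.
\]
Let $G_k(\eta)$ be the group of isomorphism classes of $h$-cobordism bundles on $E$ which are trivialized over a neighborhood of $\partial L$. Addition is juxtaposition in $D^{4k}$. An element $g$ has a torsion $\tau(g)\in\bigoplus_{j>0}H^{4j}(L,\partial L)$.

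Call an $h$-cobordism bundle \emph{combed} if it has a nowhere zero vertical vector field which points outward along the top and equals $\partial/\partial t$ wherever a product structure is prescribed.

\begin{thm}\label{spherical}
Suppose that $\eta$ has a nowhere zero section. Then there is $g\in G_k(\eta)$ such that
\begin{enumerate}
\item $\tau_{2k}(g)$ is nonzero on the relative cycle $\mathrm{pt}\times D^{4k}$;
\item every integer multiple of $g$ is combed.
\end{enumerate}
\end{thm}

\begin{proof}
Let $C=C(D^N)$ be the group of diffeomorphisms of $D^N\times I$ which are the identity near the bottom and sides. The group $SO(N)$ acts on it by conjugation. Let $Y\to Z$ be the bundle with pointed fiber $F=BC$ associated to $\eta$. By the $h$-cobordism theorem, lifts of a map $f:P\to Z$ to $Y$ classify $h$-cobordism bundles on $D(f^*\eta)$. Thus $G_k(\eta)=\pi_{4k}\Gamma(Y)$, where $\Gamma$ denotes the space of sections over $Z$.

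Conjugation with the two embeddings $v\mapsto\frac12(v\pm e_N)$ of $D^N$ in itself defines a homomorphism $C\times C\to C$. This makes $F$ a connected, homotopy associative and homotopy commutative $H$-space. By \cite[Appendix]{MM}, $H_*(F;\QQ)$ is the free graded commutative algebra on $\pi_*F\otimes\QQ$. The squaring map of $F$ multiplies a product of $n$ spherical classes by $2^n$. By (T1), the class $\tau_{2k}\in H^{4k}(F)$ is primitive, so it vanishes on decomposable elements.

The squaring map commutes with $SO(N-1)$. Since $\eta$ has a nowhere zero section, it defines a fiberwise pointed map $\psi:Y\to Y$.

Apply the reduced free $\QQ$-vector space functor to each fiber of $Y$. We obtain a fibration $\mathcal A\to Z$ whose fiber has homotopy groups $\widetilde H_*(F;\QQ)$, a Hurewicz map $Y\to\mathcal A$, and a fiberwise linear endomorphism $\Psi$ of $\mathcal A$ induced by $\psi$. Put $m=4k+z+1$ and
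\[
\Pi=\prod_{n=2}^{m}\frac{\Psi-2^n}{2-2^n}.
\]
In degrees at most $m$, the map $\Pi$ projects $\widetilde H_*(F;\QQ)$ onto the spherical classes along the decomposables. Let $\mathcal T\to Z$ be the fiberwise mapping telescope of the iterates of $\Pi$. Then the composite $Y\to\mathcal A\to\mathcal T$ rationalizes the homotopy groups of the fiber in degrees at most $m$.

Filter $Z$ by skeleta. Restricting sections of $Y$ from the $i$-skeleton to the $(i-1)$-skeleton is a fibration whose fiber is a finite product of copies of $\Omega^iF$, and likewise for $\mathcal T$. By induction and the five lemma, the map of section spaces over the $i$-skeleton rationalizes $\pi_l$ for $4k\le l\le m-i$. In particular,
\begin{equation}\label{rational}
\pi_{4k}\Gamma(Y)\otimes\QQ\cong\pi_{4k}\Gamma(\mathcal T).
\end{equation}

Parametrized Poincar\'e duality on $Z$ (\cite[Ch.~19]{MS}, or \cite[\S2]{GIW}) gives an isomorphism
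\[
\pi_{4k}\Gamma(\mathcal A)\cong H_{z+4k}(Y,Z;\QQ),
\]
under which evaluation at a point of $Z$ becomes intersection with the fiber. Proposition \ref{twisted} gives a map $P\to Y$. Let $a\in\pi_{4k}\Gamma(\mathcal A)$ correspond to the image of $[P]$. Its value $a_0\in H_{4k}(F;\QQ)$ at a point is represented by a regular fiber of $f$. So
\[
\langle\tau_{2k},a_0\rangle=\pm\langle\tau_{2k}(W)f^*\omega,[P]\rangle\ne0.
\]
By \eqref{rational}, some $g\in\pi_{4k}\Gamma(Y)$ has the same image in $\pi_{4k}\Gamma(\mathcal T)$ as a positive multiple $na$. Let $g_0\in\pi_{4k}F$ be its value at the same point. The Hurewicz image of $g_0$ differs from $na_0$ by a decomposable element. Hence $\langle\tau_{2k},g_0\rangle=n\langle\tau_{2k},a_0\rangle\neq0$, which is (1).

For (2), let $W_g$ be a bundle representing $g$. By the Alexander trick, its partial product structure extends to a fiberwise homeomorphism $E\times I\to W_g$, uniquely up to isotopy. The identification of $\Tv W_g$ with the pullback of $\eta\oplus\epsilon^1$ also extends, uniquely up to homotopy. The outward normal along the top is then a section of $S(\eta\oplus\epsilon^1)$ over $E$ which is standard on $\partial E$. If it is homotopic to the standard section relative to $\partial E$, then $W_g$ is combed.

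The homotopy class of this section is additive in $g$. It lies in $\pi_{4k}$ of the space of sections of a bundle over $Z$ with fiber $\Omega^NS^N$. This group is finite, since $\pi_iS^N$ is finite for $i>N$ when $N$ is odd. So (2) holds after we replace $g$ by a positive multiple.
\end{proof}

\subsection{Immersed version}

We allow $B$ to have boundary $\partial B=\partial_0B\cup\partial_1B$. All exotic structures and $h$-cobordism bundles are then required to be standard near $\partial_0B$, and $\Theta$ takes values in $H_{q-4\bullet}(M,M|_{\partial_1B})$. For the rest of this section we take $\partial_0B=\partial B$. We use the following results of \cite{GIW}.
\begin{enumerate}
\item[(S1)] $\cS(M)$ is a finitely generated abelian group and $\Theta\otimes\RR$ is an isomorphism. Neither changes when $M$ is replaced by a linear disk bundle over $M$ \cite[Theorem 2.2.3]{GIW}.
\item[(S2)] Let $E\to L$ be a smooth bundle and let $\iota:E\to M$ be a codimension $0$ embedding over an orientation preserving codimension $0$ immersion $\lambda:L\to B$ in general position. Extension by the given smooth structure of $M$ defines a homomorphism $\iota_*:\cS(E)\to\cS(M)$ with $\Theta\iota_*=\iota_*\Theta$ \cite[Corollary 2.4.3]{GIW}. If $\lambda$ is the identity and $\iota$ is a fiber homotopy equivalence, then $\iota_*$ is an isomorphism. This is because $\cS$ is naturally $\pi_0$ of the sections of a fiberwise homology theory \cite[\S1.5]{GIW}.
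\item[(S3)] If $\pi:E\to L$ is a linear disk bundle, then $\pi_*\Theta=\PD\circ\,\tau$ on $\cS(E)$ \cite[Proposition 2.2.4]{GIW}.
\item[(S4)] The sum of two exotic structures with disjoint supports is obtained by making both changes at once \cite[Proposition 1.5.10]{GIW}.
\end{enumerate}

\begin{defn}
A \textbf{horizontal cycle} of dimension $q-4k$ in $M$ consists of a closed connected oriented $(q-4k)$-manifold $Z$ and an embedding
\[
\tl:L=Z\times D^{4k}\to\interior M
\]
with two properties. The map $\lambda=p\tl$ is an orientation preserving immersion, and the bundle $\eta=\tl^*\Tv M|_{Z\times0}$ has a nowhere zero section.
\end{defn}

After a small perturbation we may assume that $\lambda$ is in general position. The vertical exponential map extends $\tl$ to an embedding of $E=D(\eta)\times D^{4k}$ in $M$ over $\lambda$. For $g\in G_k(\eta)$ put
\[
W(\tl,g)=(M-\interior E)\times I\ \cup\ W_g.
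\]
The gluing takes place where $W_g$ is a product, and it respects the maps to $B$. The projection to $B$ is proper and is a submersion, also on the vertical boundary faces. So $W(\tl,g)$ is a smooth bundle over $B$. The homeomorphism $E\times I\to W_g$ given by the Alexander trick makes it a topologically trivial $h$-cobordism bundle on $M$.

\begin{prop}\label{immersed}
The map $g\mapsto[W(\tl,g)]$ is a homomorphism $G_k(\eta)\to\cS(M)$, and
\[
\Theta(W(\tl,g))=\tl_*\PD\tau(g)\ \in\ \bigoplus_{j\ge k}\zeta(2j+1)H_{q-4j}(M;\QQ).
\]
The component of degree $q-4k$ is $\langle\tau_{2k}(g),\mathrm{pt}\times D^{4k}\rangle\,\tl_*[Z]$. If $g$ is combed, then the homeomorphism $h:M\to M'$ onto the top satisfies $h^*\Tv M'\cong\Tv M$ as oriented vector bundles.
\end{prop}

\begin{proof}
Additivity follows from (S4), and the formula from (S2) and (S3). Since $L\simeq Z$, there are no components with $j<k$, and the component with $j=k$ is as stated.

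Hatcher's twisted disk bundles \cite[\S2.2]{GI} are elements of $\cS(E)$ whose torsions span the rational vector space $\bigoplus_j\zeta(2j+1)H^{4j}(L,\partial L;\QQ)$. By (S1) and (S3) they generate a subgroup of finite index. So $\tau(g)$ lies in this space as well.

If $g$ is combed, extend its vector field to $W=W(\tl,g)$ by $\partial/\partial t$. The quotient of $\Tv W$ by this field restricts to $\Tv M$ on the bottom and to $\Tv M'$ on the top.
\end{proof}

\subsection{Stacking}

Let $W_1$ be a topologically trivial $h$-cobordism bundle on $M$ with top $M_1$. By (S2), the two collars of $W_1$ give isomorphisms
\[
\cS(M_1)\to\cS(W_1)\leftarrow\cS(M).
\]
Let $\rho:\cS(M_1)\to\cS(M)$ be the resulting isomorphism. It commutes with $\Theta$ if we identify $H_*(M)$ with $H_*(M_1)$ by the homeomorphism $M\to M_1$.

\begin{lem}\label{stack}
If $W_2$ is a topologically trivial $h$-cobordism bundle on $M_1$, then $[W_1\cup_{M_1}W_2]=[W_1]+\rho[W_2]$.
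\end{lem}

\begin{proof}
The bundle $W_1\cup W_2$ is obtained from $W_1$ by replacing its upper collar $M_1\times I$ with $W_2$. So, as an exotic structure on $W_1$, it is the image of $[W_2]$ in $\cS(W_1)$. By the definition of $\rho$, it is stably equivalent to the structure obtained by inserting $\rho[W_2]$ in a thin lower collar of $W_1$. Compose with the tangential homeomorphism $M\times I\to W_1$. This becomes an equivalence of stable exotic structures on $M\times I$. The structure $W_1$ on $M\times I$ is standard near the lower collar, so (S4) identifies the second structure with $[W_1]+\rho[W_2]$.
\end{proof}

\section{Main Theorems}

The remaining ingredient is a sufficient supply of horizontal cycles. We state it now and prove it in Section \ref{ss:cycles}.

\begin{lem}[Horizontal Cycle Lemma]\label{cycles}
If $N$ is odd and $k>0$, the classes $\tl_*[Z]$ of horizontal cycles span $H_{q-4k}(M;\QQ)$.
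\end{lem}

\subsection{Realization}

\begin{thm}\label{main}
Let $M\to B$ be a smooth bundle with compact oriented fibers of odd dimension $N\ge5$ and with $\Tv M$ oriented. Let $B$ be a compact oriented manifold of any dimension, with $\partial B=\partial_0B\cup\partial_1B$. Then $\cS(M)$ has a subgroup of finite index, all of whose elements are represented by topologically trivial $h$-cobordism bundles on $M$.
\end{thm}

\begin{proof}
First double $B$ along $\partial_1B$, and double $M$ with it. A structure on $M$ can be made constant in a collar of $\partial_1B$ and then doubled. So restriction from the double is a surjection onto $\cS(M)$. It preserves finite index and takes $h$-cobordism bundles to $h$-cobordism bundles. We may therefore assume $\partial_0B=\partial B$.

By Lemma \ref{cycles}, choose horizontal cycles $\tl_i:L_i\to M$, $1\le i\le s$, whose classes form a basis of $H_{q-4\bullet}(M)$. For each of them choose $g_i$ as in Theorem \ref{spherical}, and put $a_i=[W(\tl_i,g_i)]$. By Proposition \ref{immersed}, $\Theta(a_i)$ is a nonzero multiple of $\tl_{i*}[Z_i]$ plus terms of lower degree. So the $\Theta(a_i)$ also form a basis. By (S1), the $a_i$ generate a subgroup of finite index. The same is then true of the elements $ea_i$, where $e$ is the order of the torsion subgroup of $\cS(M)$.

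Given integers $n_i$, we realize $\sum en_ia_i$ by induction, starting from $M\times I$. Suppose that $W_1$ represents $\sum_{j<i}en_ja_j$, and that the homeomorphism $h:M\to M_1$ onto its top satisfies $h^*\Tv M_1\cong\Tv M$.

The map $h\tl_i$ is a continuous injective lift of the immersion $\lambda_i$. Approximate it by a smooth lift $\tl_i':L_i\to M_1$ of $\lambda_i$. This is an immersion because $\lambda_i$ is one. The pairs of distinct points of $L_i$ with the same image in $B$ form a compact set, so $\tl_i'$ is injective if the approximation is close enough. Thus $\tl_i'$ is a horizontal cycle in $M_1$, and its bundle $\eta$ is isomorphic to that of $\tl_i$.

By Proposition \ref{immersed}, $\rho[W(\tl_i',g_i)]$ and $a_i$ have the same image under $\Theta$. Their difference is therefore killed by $e$. Put $W_2=W(\tl_i',en_ig_i)$. Then $\rho[W_2]=en_ia_i$, and by Lemma \ref{stack} the bundle $W_1\cup W_2$ represents $\sum_{j\le i}en_ja_j$. Since $en_ig_i$ is combed, the hypothesis on the vertical tangent bundle holds for the new top. This completes the induction.
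\end{proof}

\begin{prop}\label{sharp}
Let $N=1$ or $3$ and let $M=D^N\times S^{4k}\to S^{4k}$. Then $\cS(M)$ has rank one, but $\tau(W)=0$ and $\Theta(W)=0$ for every topologically trivial $h$-cobordism bundle $W$ on $M$.
\end{prop}

\begin{proof}
The rank is given by (S1). The group $\Diff_\partial(D^N)$ is contractible, by convexity for $N=1$ and by Hatcher's theorem \cite{Ha} for $N=3$. So the top of $W$ is a trivial bundle. By \eqref{top} we get $\tau(W)=0$, and (S3) gives $\Theta(W)=0$.
\end{proof}

\subsection{Values of the higher torsion}

\begin{thm}\label{values}
In the situation of Theorem \ref{main}, let $B$ be closed. Let $\mathcal V$ be the rational vector space
\[
\mathcal V=\bigoplus_{k>0}\zeta(2k+1)\,p_*H_{q-4k}(M;\QQ).
\]
If $M'$ is the top of a topologically trivial $h$-cobordism bundle on $M$, then $\PD\tau(M',M)\in\mathcal V$. Every element of $\mathcal V$ has a positive integer multiple of this form.
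\end{thm}

\begin{proof}
For every such $h$-cobordism bundle $W$ we have
\begin{equation}\label{push}
\PD\tau(W,M)=p_*\Theta(W).
\end{equation}
This is the formula of Goette and Igusa for the structure $W$ on $M\times I$. It can be checked as follows. Embed $M$ fiberwise in the interior of $D^n\times B$ for large $n$. Stabilize $W$ by the normal disk bundle and extend it by a product to an $h$-cobordism bundle on $D^n\times B$. This does not change the left side of \eqref{push}. By (S1) and (S2) it does not change the right side. For $D^n\times B$ the formula is (S3).

By \eqref{top} and \eqref{push}, $\PD\tau(M',M)=2p_*\Theta(W)$. The elements $a_i$ in the proof of Theorem \ref{main} generate a subgroup of finite index, and their images form a basis of $H_{q-4\bullet}(M)$. By Proposition \ref{immersed}, the rational span of $\Theta(\cS(M))$ is therefore exactly $\bigoplus_k\zeta(2k+1)H_{q-4k}(M;\QQ)$. This gives the first assertion, and Theorem \ref{main} gives the second.
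\end{proof}

\begin{cor}\label{disks}
Let $N\ge5$ be odd and let $k>0$.
\begin{enumerate}
\item The homomorphism $\tau_{2k}:\pi_{4k}B\Diff_\partial(D^N)\to\RR$ is nonzero.
\item For every nonempty compact oriented smooth $N$-manifold $X$, the kernel of $\pi_{4k}B\Diff(X)\to\pi_{4k}B\Homeo(X)$ has an element of infinite order.
\item The map $BC(D^n)\to\cH(*)$ is surjective on all rational homotopy groups for $n\ge4$. It is zero on them for $n\le3$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $Z$ to be a point in Theorem \ref{spherical}. The top of $W_g$ gives a $D^N$-bundle over $S^{4k}$ with trivialized boundary. Its torsion is $2\tau(g)\ne0$ by \eqref{top}. This proves (1). Inserting this bundle in $X\times S^{4k}$ gives a bundle with the same torsion, by (T1). It is topologically trivial by the Alexander trick. This proves (2).

By the stable parametrized $h$-cobordism theorem \cite{WJR} and Borel's calculation \cite{Bo}, $\pi_i\cH(*)\otimes\QQ$ is $\QQ$ for $i=4k>0$ and is zero otherwise. By stability, $\tau_{2k}$ is defined on $\pi_{4k}\cH(*)$. The elements in (1) for $N=5$ map to elements with nonzero torsion under
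\[
B\Diff_\partial(D^4\times I)\to BC(D^4)\to BC(D^n)\to\cH(*),\qquad n\ge4.
\]
This proves surjectivity, and shows that $\tau_{2k}$ detects $\pi_{4k}\cH(*)\otimes\QQ$. By Proposition \ref{sharp} and the Alexander trick, $\tau_{2k}$ vanishes on $\pi_{4k}BC(D^3)$. The maps for $n<3$ factor through $BC(D^3)$.
\end{proof}

\subsection{Horizontal Cycle Lemma}\label{ss:cycles}

\begin{proof}[Proof of Lemma \ref{cycles}]
We may assume $q\ge4k$. Put $\nu=\Tv M\oplus\epsilon^{4k}$. Its rank $n=N+4k$ is odd.

\smallskip
\emph{Step 1. For every open set $O\subset\interior M$, the space $H_{q-4k}(O;\QQ)$ is spanned by closed connected oriented submanifolds $Z\subset O$ with normal bundle isomorphic to $\nu|_Z$.}

An integral class is carried by a compact codimension $0$ submanifold $A\subset O$, where it is dual to a class $\theta\in H^n(A,\partial A;\ZZ)$. Let $S^\nu$ be the fiberwise one point compactification of $\nu$. We look for a section of $S^\nu$ over $A$ which equals $\infty$ on $\partial A$ and pulls the Thom class back to a positive multiple of $\theta$.

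A cocycle representing $\theta$ defines such a section over $\partial A$ and the $(n+1)$-skeleton. The later obstruction cochains take values in $\pi_iS^n$ for $i>n$. Using a trivial summand of $\nu$, we get fiberwise pointed self-maps of $S^\nu$ of every degree. The telescope of the self-maps of $S^n$ of degrees $2,3,4,\dots$ is the rationalization of $S^n$. This is $K(\QQ,n)$ because $n$ is odd. So any finite set of elements of $\pi_iS^n$, $i>n$, is killed by a self-map of positive degree. Composing the partial section with such a map kills the next obstruction cochain. After finitely many steps we obtain the desired section.

Make this section transverse to the zero section. Its zero set represents a positive multiple of the given class and has normal bundle $\nu$. Now pass to its components.

\smallskip
\emph{Step 2. For $O=\interior M$ we may require in addition that $\Tv M|_Z$ has a nowhere zero section.}

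Let $Z_0$ be as in Step 1 and put $\eta_0=\Tv M|_{Z_0}$. Identify an open tubular neighborhood of $Z_0$ with $\eta_0\oplus\epsilon^{4k}$. Let $O'$ be the part where the $\eta_0$-coordinate is nonzero. On the tubular neighborhood, $\Tv M$ is isomorphic to the pullback of $\eta_0$. So it has a nowhere zero section over $O'$.

The set $O'$ is homotopy equivalent to $S(\eta_0)$. Since $N$ is odd, the rational Euler class of $\eta_0$ vanishes. By the Gysin sequence, $[Z_0]$ lies in the image of $H_{q-4k}(O';\QQ)$. Apply Step 1 to $O'$.

\smallskip
\emph{Step 3. Every $Z$ as in Step 2 is isotopic to the core of a horizontal cycle.}

We use Gromov's theorem on directed embeddings (\cite[2.4.5]{Gr}, \cite[\S\S4.4--4.5]{EM}), which says the following. Let an open $q$-manifold be embedded in a manifold of larger dimension, and let $\mathcal O$ be an open set of tangent $q$-planes of the ambient manifold. Suppose that the tangent plane field of the embedding can be deformed into $\mathcal O$ through plane fields along the embedding. Then the embedding is isotopic to one whose tangent planes lie in $\mathcal O$.

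The summand $\epsilon^{4k}$ of the normal bundle extends $Z$ to an embedding $Z\times\RR^{4k}\to\interior M$. The normal bundle of this embedding along $Z$ is isomorphic to $\eta=\Tv M|_Z$. So we have two monomorphisms $\eta\to TM|_Z$: the one onto this normal bundle, and the vertical inclusion. They are sections of a bundle whose fiber is the Stiefel manifold of $N$-frames in $\RR^{N+q}$. This fiber is $(q-1)$-connected and $\dim Z=q-4k<q$. Hence the two monomorphisms are homotopic.

Take orthogonal complements and extend the homotopy from $Z$ to $Z\times\RR^{4k}$. This deforms the tangent plane field into the open set of $q$-planes transverse to the fibers of $p$. Gromov's theorem gives an isotopic embedding $\tl$ for which $p\tl$ is an immersion. Restrict it to $Z\times D^{4k}$, and reflect $D^{4k}$ if necessary so that $p\tl$ preserves orientation. The isotopy changes neither the homology class of $Z$ nor the isomorphism class of $\eta$. So $\tl$ is the required horizontal cycle.
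\end{proof}

\end{document}
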